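\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}
\usepackage[capitalise]{cleveref}

\newcommand{\mc}{\mathcal}
\newcommand{\E}{\mathop{\mathbf{E}}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}
\title{Exponential Bounds On Parallel Repetition\\ For Multiplayer Games With Entangled Players}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove two exponential parallel repetition theorems for multiplayer games in which the players share entanglement. The first holds for any number of players. It applies whenever the support of the question distribution can be grown into a product set by repeatedly adding the fourth corner of a rectangle, and so it covers all connected games and all playerwise connected games. For such a game $\mc G$, entangled players win a $\val^*(\mc G)+\eps$ fraction of $n$ copies with probability $2^{-\Omega(n)}$.

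The second applies to 3-player games with support $\{(1,0,0),(0,1,0),(0,0,1)\}$. Girish, Mittal, Raz and Zhan proved polynomial decay for these games against classical players. We prove exponential decay against entangled players. Together, the two theorems give exponential decay for every 3-player game with binary questions and entangled value less than one, unless its support is one of eight affine planes of $\mathbb F_2^3$.

The first proof uses analytic continuation in the question distribution, which is allowed to take complex values. The second uses an operator inequality that lets us resample the questions of two entangled players independently.
\end{abstract}

\section{Introduction}

In a $k$-player game $\mc G$, a referee draws a tuple of questions $q=(q^1,\dots,q^k)$ from a distribution $\mu$ and hands $q^j$ to player $j$. Each player returns an answer without talking to the others, and a predicate of all the questions and answers decides whether they win. The best winning probability of classical players is the \emph{value} $\val(\mc G)$. If the players may also measure a shared quantum state, the supremum of their winning probability is the \emph{entangled value} $\val^*(\mc G)\geq \val(\mc G)$. In the repeated game $\mc G^{\otimes n}$, they receive the questions of $n$ independent copies at once and have to win all of them. The parallel repetition problem asks whether a value less than one decays exponentially in $n$.

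For two players the answer is yes. Raz \cite{Raz98} proved this for the classical value. For the entangled value, Yuen \cite{Yue16} proved polynomial decay, and exponential decay was established in 2026 (see \cite{Ope26,Jai26}).

For three or more classical players, Verbitsky \cite{Ver96} showed that the value tends to zero, and there are effective bounds for several classes of games. These are mostly defined by the support of $\mu$.
\begin{enumerate}
\item \textbf{Connected games.} Join two tuples of the support if they differ in the question of one player. If this graph is connected, the value decays exponentially \cite{DHVY17}.

\item \textbf{Playerwise connected games.} Join two questions of player $j$ if some choice of questions for the other players extends both to tuples of the support. We say that \emph{player $j$ is connected} if this graph is connected. Polynomial decay was proved in \cite{GHMRZ22} when every player is connected. The same work handles the four-point AND support $\{(x,y,xy):x,y\in\{0,1\}\}$, in which two of the three players are connected.

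\item \textbf{The Hamming weight one support} $\mc S=\{(1,0,0),(0,1,0),(0,0,1)\}$. Girish, Mittal, Raz and Zhan \cite{GMRZ22} proved polynomial decay for these games, and thereby for all 3-player games with binary questions. This support carries the anti-correlation game, whose non-signalling value does not decay at all \cite{HY19}.

\item \textbf{The GHZ support and XOR games.} Exponential decay holds for the GHZ game \cite{BKM23} and for all XOR games \cite{BM26}. Weaker bounds hold for arbitrary predicates on the GHZ support \cite{LLM26} and for pairwise connected 3-player games \cite{BBKLMM25}.
\end{enumerate}

Much less is known for three or more entangled players. There are exponential bounds for product distributions \cite{CWY15}, for distributions of full support (which reduce to product distributions), for anchored games \cite{BVY17}, and for games that cannot be won even by sub-non-signalling strategies \cite{LW16}. Verbitsky's argument does not apply to entangled players. We are not aware of any earlier bound tending to zero for the entangled value of all games in any one of the first three classes above.

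We prove exponential bounds for all three. The first two classes are special cases of the following definition. Given $J\subseteq[k]$, we write a question tuple as $(u,v)$, where $u$ lists the questions of the players in $J$ and $v$ lists the rest.

\begin{definition}\label{def:completable}
Let $\mc Q$ be a set of question tuples. A \emph{completion step} chooses $J\subseteq[k]$ and tuples $(u,v),(u',v),(u',v')\in\mc Q$, and adds $(u,v')$ to $\mc Q$. We call $\mc Q$ \emph{completable} if some sequence of completion steps turns it into a union of product sets, such that no question of any player occurs in two of these sets.
\end{definition}

Every support is completable when $k=2$. For general $k$, a support is completable as soon as all but one of the players are connected (\cref{prop:examples}). Below, $\mu_{\min}$ is the least nonzero probability in $\mu$, and $\mc A$ is the set of answer tuples.

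\begin{theorem}\label{thm:main}
For every completable set $\mc Q$ there is a constant $C$ such that the following holds. Let $\mc G$ be a game whose question distribution $\mu$ has support $\mc Q$. Let $\eps>0$, and put $\kappa=\min\{\eps,\mu_{\min},1/\ln(8|\mc A|)\}$. Then for every $n$, entangled players win at least $(\val^*(\mc G)+\eps)n$ of $n$ parallel copies with probability at most $2\exp(-\kappa^Cn)$.

In particular, if $\val^*(\mc G)<1$ then $\val^*(\mc G^{\otimes n})\leq 2^{-\Omega(n)}$.
\end{theorem}

The set $\mc S$ admits no completion step, and it needs a different argument.

\begin{theorem}\label{thm:weight}
Let $\mc G$ be a 3-player game whose question distribution $\mu$ has support $\mc S$, and suppose that $\val(\mc G)<1$. Let $\ell$ be the size of the smallest of the three answer sets. Then for every $n$,
\[\val^*(\mc G^{\otimes n})\leq 17\cdot 2^{-\mu_{\min}n/(48\ell^3)}.\]
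\end{theorem}

This strengthens the main theorem of \cite{GMRZ22} from polynomial to exponential decay, and from classical to entangled players. It also shows that entangled players cannot reproduce the non-signalling counterexample of \cite{HY19}. Combining the two theorems gives the following.

\begin{theorem}\label{thm:binary}
Let $\mc G$ be a 3-player game with binary questions, arbitrary finite answer sets, and $\val^*(\mc G)<1$. Suppose that its support is not one of the eight planes in $\mathbb F_2^3$ given by
\[x+y+z=c,\qquad x+y=c,\qquad y+z=c,\qquad x+z=c\qquad(c\in\mathbb F_2).\]
Then $\val^*(\mc G^{\otimes n})\leq 2^{-\Omega(n)}$.
\end{theorem}

We do not settle the eight planes, and so we do not obtain a theorem for all games. On six of the planes, the questions of two players determine each other. Classically those two players can be merged, but merging entangled players may increase the value. We also note that the constant $C$ in \cref{thm:main} depends on $\mc Q$. For $k=2$ the theorem gives a short new proof of exponential decay for each entangled game, but the rates in \cite{Ope26,Jai26} are much better and do not depend on the question set.

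\subsection{Proof Overview}

The proof of \cref{thm:main} runs backwards through the completion steps, and is described in the first two paragraphs below. The third describes the proof of \cref{thm:weight}.

\paragraph{Start from product sets (\cref{sec:product}).} When the questions are independent, conditioning on a local event for each player reveals little about a typical coordinate. Uhlmann's theorem then turns the conditioned state into a strategy for one copy. This argument comes from \cite{JPY14,CS14,CWY15}, and we add random sampling of coordinates, as in \cite{Rao11}, to get a concentration bound. We include the proof because we need this form of the bound.

\paragraph{Undo a completion step (\cref{sec:continuation}).} Let $\mu_z$ be obtained from $\mu$ by moving mass proportional to $z$ around the rectangle. For $z>0$ its support is larger, so concentration holds by induction. The rate vanishes as $z\to0$, and so we cannot simply pass to the limit.

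Instead, we score the players on a hidden random sample of $m$ coordinates. The sampled questions are drawn from $\mu$, and all the others from $\mu_z$. The expected score is a polynomial $\varphi(z)$ of degree at most $n-m$. The main observation is that $\mu_z$ defines a contraction between $L^2$ spaces for every \emph{complex} $z$ in the unit disc. Contractions tensorize and extend to vector-valued functions. Hence $|\varphi(z)|\leq(2|\mc A|)^m$ on the disc, whatever $n$ is and however much entanglement is used. Induction gives a much better bound on a real interval that ends close to $0$, and Hadamard's three-circles theorem carries that bound to $z=0$.

Enlarging the support along paths was used for classical projection games in \cite{BBKLM24}. There each step is a Cauchy--Schwarz inequality that relies on the projection property. Analytic continuation needs no assumption on the predicate.

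\paragraph{Make Alice and Charlie guess Bob's question (\cref{sec:weight}).} As in \cite{GMRZ22}, we first arrange that Bob rarely receives $1$. We condition on his question and answer, and guess Charlie's answers on the few coordinates where Bob received $1$. Winning then becomes the intersection of an event for Alice and an event for Charlie. We show that such an intersection keeps a polynomially related probability when their questions are resampled independently, even if they are entangled.

Resampling creates many coordinates in which all three players receive $0$. There Alice and Charlie are both consistent with Bob, so they are inconsistent with each other. Comparing their answers therefore reveals exactly where Bob received $1$. They have too little information to do this.

\section{Preliminaries}

We write $[n]=\{1,\dots,n\}$, and $\delta_q$ for the point mass at $q$. We use the following standard inequalities.
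\begin{itemize}
\item (Hoeffding) A sum of $n$ independent random variables in $[0,1]$ deviates from its mean by $tn$ in a given direction with probability at most $e^{-2t^2n}$.
\item (Chernoff) A binomial random variable with mean $\lambda$ is at most $\lambda/2$ with probability at most $e^{-\lambda/8}$.
\item (Maclaurin) If $t_1,\dots,t_n\geq0$ and $S$ is a uniform $m$-subset of $[n]$, then $\E_S\prod_{i\in S}t_i\leq(\frac1n\sum_it_i)^m$.
\end{itemize}

\begin{lemma}\label{lem:circles}
Let $0<\theta<1$ and let $\varphi$ be a polynomial. Suppose that $|\varphi|\leq M$ on the closed complex unit disc, and that $|\varphi|\leq L$ on the real interval $[\theta^2/11,1]$. Then $|\varphi(0)|\leq L^{1-\theta}M^\theta$.
\end{lemma}
\begin{proof}
Let $\rho=2^\theta$ and $z(\zeta)=(\rho+\rho^{-1}-\zeta-\zeta^{-1})/5$. For $1\leq|\zeta|\leq2$ we have $|z(\zeta)|\leq1$. For $|\zeta|=1$, the number $z(\zeta)$ is real and at least
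\[(\rho+\rho^{-1}-2)/5\geq(\theta\ln2)^2/5\geq\theta^2/11.\]
So the holomorphic function $\varphi(z(\zeta))$ is bounded by $L$ on $|\zeta|=1$ and by $M$ on $|\zeta|=2$. By Hadamard's three-circles theorem it is bounded by $L^{1-\theta}M^\theta$ on $|\zeta|=2^\theta$. Finally, $z(\rho)=0$.
\end{proof}

\subsection{Quantum Information}

All Hilbert spaces are finite dimensional. An \emph{effect} is an operator $F$ with $0\preceq F\preceq I$, and a \emph{measurement} is a family of effects that sum to $I$. The fidelity of two positive operators is $\mathsf F(\rho,\sigma)=\|\sqrt\rho\sqrt\sigma\|_1$. The conditional von Neumann entropy $H(X|R)$ is measured in nats.

We need four standard facts (see \cite{Tom16,Wat18}). In the first three, $\rho_{XR}$ is a state in which $X$ is classical and takes $N$ values.
\begin{itemize}
\item[(F1)] If $\rho_{XR}\preceq\alpha^{-1}(I/N)\otimes\sigma$ with $\sigma\succeq0$ and $\Tr\,\sigma\leq1$, then $H(X|R)\geq\ln N-\ln(1/\alpha)$.
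\item[(F2)] If $X=(X_1,\dots,X_n)$, then $H(X|R)\leq\sum_iH(X_i|R)$.
\item[(F3)] If $d=\ln N-H(X|R)$, then $\mathsf F(\rho_{XR},(I/N)\otimes\rho_R)\geq e^{-d/2}$.
\item[(F4)] (Uhlmann) If two vectors $\Phi,\Phi'\in K\otimes R$ have reduced operators $\rho,\rho'$ on $R$, then some unitary $U$ on $K$ satisfies $\langle\Phi',(U\otimes I)\Phi\rangle=\mathsf F(\rho',\rho)$.
\end{itemize}

\subsection{Multi-player Games}

It is convenient to allow real payoffs in place of predicates.

\begin{definition}
A $k$-player game consists of finite sets $\mc X=\mc X^1\times\dots\times\mc X^k$ and $\mc A=\mc A^1\times\dots\times\mc A^k$, a distribution $\mu$ on $\mc X$, and a payoff $w:\mc X\times\mc A\to[0,1]$. A \emph{strategy} consists of a unit vector $\psi\in H_1\otimes\dots\otimes H_k$ and, for each player $j$ and each $x\in\mc X^j$, a measurement $\{M_j^x(b)\}_{b\in\mc A^j}$ on $H_j$. On questions $q$ it gives answers $a$ with probability
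\[p(a|q)=\Big\langle\psi,\Big(\bigotimes_jM_j^{q^j}(a^j)\Big)\psi\Big\rangle.\]
The entangled value $\val^*(\mu,w)$ is the supremum of the expected payoff over all strategies.
\end{definition}

We take $\mc X^j$ to be the set of questions that player $j$ receives with positive probability. Completion steps do not change these sets. Note that $p(a|q)$ is defined for every $q\in\mc X$, including tuples outside the support. By Naimark's theorem, we may assume that all measurements are projective.

\begin{definition}
An \emph{$n$-fold strategy} is a strategy with question sets $(\mc X^j)^n$ and answer sets $(\mc A^j)^n$. When it is played on independent questions $q_1,\dots,q_n\sim\mu$ and gives answers $a_1,\dots,a_n$, we write $w_i=w(q_i,a_i)$ and $W=\frac1n\sum_iw_i$.
\end{definition}

If we fix the questions outside a set $T\subseteq[n]$ and discard the answers there, an $n$-fold strategy becomes a $|T|$-fold strategy.

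\section{Main Results}

\begin{definition}\label{def:good}
A set $\mc Q$ of question tuples is \emph{good} if there is a constant $C\geq1$ with the following property. Let $0<\kappa\leq1/2$, let $\mu$ have support $\mc Q$ and $\mu_{\min}\geq\kappa$, and let $\ln|\mc A|\leq1/\kappa$. Then for every payoff $w$, every $n$ and every $n$-fold strategy,
\[\Pr[W\geq\val^*(\mu,w)+\kappa]\leq2\exp(-\kappa^Cn).\]
\end{definition}

To show that $\mc Q$ is good, it suffices to prove a bound $K\exp(-c\kappa^Cn)$ where $K\geq2$, $c>0$ and $C$ depend only on $\mc Q$. Indeed, a probability is at most its own $(1/\log_2K)$-th power, which reduces $K$ to $2$. Constant factors in the exponent can then be absorbed into $C$, because $\kappa\leq1/2$.

\begin{proposition}\label{prop:base}
Let $\mc Q$ be a union of product sets, such that no question of any player occurs in two of them. Then $\mc Q$ is good.
\end{proposition}

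\begin{proposition}\label{prop:step}
Let $\mc Q'$ be obtained from $\mc Q$ by one completion step. If $\mc Q'$ is good, then so is $\mc Q$.
\end{proposition}

By induction on the number of steps, these two propositions show that every completable set is good. This is \cref{thm:main}. We prove the propositions in \cref{sec:product,sec:continuation}, and \cref{thm:weight} in \cref{sec:weight}. The rest of this section derives the consequences stated in the introduction.

\subsection{Completable Supports}

\begin{proposition}\label{prop:examples}
A support $\mc Q$ is completable if $k=2$, or if at least $k-1$ players are connected. In particular, the supports of connected games and of playerwise connected games are completable.
\end{proposition}
\begin{proof}
Apply completion steps until none adds a new tuple, and call the result $\overline{\mc Q}$. If $k=2$, then $\overline{\mc Q}$ is a bipartite graph in which the ends of every path of length three are adjacent. So each of its components is complete bipartite.

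Now let $k$ be arbitrary and take $J=\{j\}$. Suppose that the questions $u,u'$ of player $j$ are joined, so that $(u,v),(u',v)\in\mc Q$ for some $v$. Then for every $v'$ we have $(u,v')\in\overline{\mc Q}$ if and only if $(u',v')\in\overline{\mc Q}$. Hence, if player $j$ is connected, membership in $\overline{\mc Q}$ does not depend on the question of player $j$. If this holds for $k-1$ players, then $\overline{\mc Q}=\mc X$. Finally, in a connected game every player is connected.
\end{proof}

\begin{proof}[Proof of \cref{thm:binary}]
Call the players Alice, Bob and Charlie, and let $\mc Q\subseteq\{0,1\}^3$ be the support. Note that $\val(\mc G)\leq\val^*(\mc G)<1$.

We first handle a special case. Suppose that $|\mc Q|\leq3$ and that the questions of Bob and Charlie determine each other. Merge them into one player who gives both answers, and call the resulting 2-player game $\mc G'$. Then $\val(\mc G')=\val(\mc G)$ and $\val^*(\mc G^{\otimes n})\leq\val^*(\mc G'^{\otimes n})$. The support of $\mc G'$ is a bipartite graph with at most three edges, so it is a forest. For any entangled strategy, the answer distributions on two adjacent edges have the same marginal at their common vertex. They can therefore be glued along the forest into one distribution over classical strategies. So $\val^*(\mc G')=\val(\mc G')<1$, and \cref{thm:main} applies to $\mc G'$.

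Next suppose that two points of $\mc Q$ differ in exactly one position, say Alice's. Completion steps then give $\{0,1\}\times\mc Q_{BC}$, where $\mc Q_{BC}$ is the projection of $\mc Q$ to Bob and Charlie. If $\mc Q_{BC}$ is a product set, we are done by \cref{thm:main}. If it has three points, steps with $J=\{\text{Bob}\}$ give all of $\{0,1\}^3$, and we are done again. Otherwise $\mc Q_{BC}$ is $\{00,11\}$ or $\{01,10\}$. Then $\mc Q$ is an excluded plane if $|\mc Q|=4$, and falls under the special case if not.

Finally, suppose that no two points of $\mc Q$ differ in exactly one position. Then $\mc Q$ is an antipodal pair, or all its points have the same parity. An antipodal pair and a single point are completable. Two points of the same parity fall under the special case, after permuting the players. Three such points form $\mc S$ after relabelling the questions, so \cref{thm:weight} applies. Four such points form an excluded plane.
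\end{proof}

\section{Start from Product Sets}\label{sec:product}

In the next two lemmas, $\pi$ is the uniform distribution on a product set $\mc X$, and $v=\val^*(\pi,w)$. We fix an $n$-fold strategy with projective measurements and play it on questions drawn from $\pi^{\otimes n}$.

\begin{lemma}\label{lem:condition}
Let $E=E_1\wedge\dots\wedge E_k$, where the event $E_j$ depends only on the questions and answers of player $j$. If $\Pr[E]=\alpha>0$, then
\[\E[W\mid E]\leq v+2k\sqrt{\ln(1/\alpha)/n}.\]
\end{lemma}
\begin{proof}
Let $N_j=|\mc X^j|$. Give player $j$ an extra register holding the uniform superposition over $(\mc X^j)^n$, and let $K_j$ be her enlarged space. Let $\Psi\in\bigotimes_jK_j$ be the joint state. Measuring the extra register and then answering according to the strategy is a single projective measurement on $K_j$. These measurements on $\Psi$ reproduce the play of the game. Let $\Pi_j$ be the projector for $E_j$, and put
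\[\Phi=\alpha^{-1/2}(\Pi_1\otimes\dots\otimes\Pi_k)\Psi.\]
The same measurements on $\Phi$ reproduce the play conditioned on $E$.

Fix $j$, and let $R$ consist of the spaces of the other players. Let $\rho_{XR}$ be the state obtained from $\Phi$ by measuring the questions $X=(X_1,\dots,X_n)$ of player $j$ and discarding the rest of $K_j$. If we had applied only the projectors $\Pi_l$ with $l\neq j$ to $\Psi$, the same procedure would give $(I/N_j^n)\otimes\sigma$ for some $\sigma$ of trace at most one. This operator is the sum of the positive contributions of $\Pi_j$ and $I-\Pi_j$, and the first contribution is $\alpha\rho_{XR}$. So (F1) and (F2) show that the numbers $d_{ij}=\ln N_j-H(X_i|R)$ satisfy
\begin{equation}\label{eq:budget}
\sum_{i=1}^nd_{ij}\leq\ln(1/\alpha).
\end{equation}

Now fix $i$ as well. For $x\in\mc X^j$, let $T_j^x$ be $\sqrt{N_j}$ times the projector onto $X_i=x$. Thus $\E_x(T_j^x)^2=I$ for uniform $x$. If $\rho_x$ is the reduced operator of $T_j^x\Phi$ on $R$, then by (F3),
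\[\E_x\mathsf F(\rho_x,\rho_R)=\mathsf F\big(\rho_{X_iR},(I/N_j)\otimes\rho_R\big)\geq e^{-d_{ij}/2}.\]
By (F4), there are unitaries $U_j^x$ on $K_j$ with
\[\E_x\|T_j^x\Phi-U_j^x\Phi\|^2\leq2-2e^{-d_{ij}/2}\leq d_{ij}.\]

For $q\in\mc X$, let $T^q=\bigotimes_jT_j^{q^j}$ and $U^q=\bigotimes_jU_j^{q^j}$. We telescope:
\[T^q-U^q=\sum_j\Big(\bigotimes_{l<j}T_l^{q^l}\Big)\otimes\big(T_j^{q^j}-U_j^{q^j}\big)\otimes\Big(\bigotimes_{l>j}U_l^{q^l}\Big).\]
Apply the $j$-th term to $\Phi$, and average its squared norm over $q\sim\pi$. The unitaries with $l>j$ do not affect the norm. The factors with $l<j$ average to the identity, since the questions are independent. The result is at most $d_{ij}$, and so
\[\Big(\E_q\|T^q\Phi-U^q\Phi\|^2\Big)^{1/2}\leq\sum_j\sqrt{d_{ij}}.\]

Let $B_j(b)$ be the projector on $K_j$ for the event that the $i$-th answer of player $j$ is $b$. Define the effect $O^q=\sum_aw(q,a)\bigotimes_jB_j(a^j)$. Then
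\[\E[w_i\mid E]=\E_q\langle T^q\Phi,O^qT^q\Phi\rangle,\qquad \E_q\langle U^q\Phi,O^qU^q\Phi\rangle\leq v.\]
The inequality holds because its left side is the payoff of a strategy for one copy: share $\Phi$, apply $U_j^{q^j}$, and measure $B_j$. Both $T^q\Phi$ and $U^q\Phi$ have mean squared norm one. So Cauchy--Schwarz gives $\E[w_i\mid E]\leq v+2\sum_j\sqrt{d_{ij}}$. Averaging over $i$ and using \eqref{eq:budget} proves the lemma.
\end{proof}

\begin{lemma}\label{lem:free}
Let $K=|\mc X||\mc A|$. For every $0<\eps\leq1$,
\[\Pr[W\geq v+\eps]\leq3\exp\Big(-\frac{\eps^3n}{96k^2\ln(4K)}\Big).\]
\end{lemma}
\begin{proof}
Let $\delta=(\eps/4k)^2$ and $M_t=\E(1+W)^t$. For independent uniform indices $i_1,\dots,i_t\in[n]$ we have
\[M_{t+1}=\E\Big[(1+W)\prod_{s\leq t}(1+w_{i_s})\Big].\]
Fix the indices. The questions and answers in these coordinates split the probability space into at most $K^t$ events, each of the form in \cref{lem:condition}. The product is constant on each of them. On an event of probability at least $e^{-\delta n}$, the conditional mean of $W$ is at most $v+\eps/2$. The other events have total probability at most $K^te^{-\delta n}$. Therefore
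\[M_{t+1}\leq(1+v+\eps/2)M_t+2^{t+1}K^te^{-\delta n}.\]
Take $m=\lfloor\delta n/\ln(4K)\rfloor$. The error terms for $t<m$ sum to at most $(4K)^me^{-\delta n}\leq1$, so $M_m\leq2(1+v+\eps/2)^m$. By Markov's inequality,
\[\Pr[W\geq v+\eps]\leq2\Big(\frac{1+v+\eps/2}{1+v+\eps}\Big)^m\leq2e^{-\eps m/6},\]
which gives the stated bound.
\end{proof}

\begin{proof}[Proof of \cref{prop:base}]
Split $w$ into a sum of payoffs, one supported on each product set. Every player knows which set the question tuple came from, so they can use a separate strategy for each. Hence $\val^*(\mu,w)$ is the sum of the values of the parts. By a union bound, it suffices to bound $\Pr[W\geq v+\eps]$ when $w$ is supported on one product set $\mc R$, where $v=\val^*(\mu,w)$ and $\eps=\kappa/|\mc Q|$.

Let $r=|\mc R|$, let $\pi$ be uniform on $\mc R$, and put $w'(q,a)=\mu(q)w(q,a)$. Then $\val^*(\pi,w')=v/r$. After the game is played, independently mark each coordinate $i$ having $q_i\in\mc R$ with probability $\kappa/\mu(q_i)$. Let $T$ be the set of marked coordinates, and let $\Sigma=\sum_{i\in T}w'(q_i,a_i)$.

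The size of $T$ is binomial with mean $\kappa rn$. Given all questions and answers, $\Sigma$ is a sum of independent variables in $[0,1]$ with mean $\kappa nW$. By Hoeffding's inequality, except with probability $3\exp(-\kappa^2\eps^2n/8)$,
\[\big||T|-\kappa rn\big|\leq\kappa\eps n/4\qquad\text{and}\qquad\Sigma\geq\kappa nW-\kappa\eps n/4.\]
If these hold and $W\geq v+\eps$, then $\Sigma-(v/r)|T|\geq\kappa\eps n/2$. It follows that
\begin{equation}\label{eq:marked}
|T|\geq\kappa n/2\qquad\text{and}\qquad\Sigma/|T|\geq v/r+\kappa\eps/2.
\end{equation}
Conditioned on $T$ and on the questions outside $T$, the questions in $T$ are independent and uniform on $\mc R$. We may therefore apply \cref{lem:free} with deviation $\kappa\eps/2$. Since $\ln(4r|\mc A|)=O(1/\kappa)$, the event \eqref{eq:marked} has probability at most $3\exp(-\Omega(\kappa^8n))$. The implied constants depend only on $\mc Q$, so $\mc Q$ is good.
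\end{proof}

\section{Undo a Completion Step}\label{sec:continuation}

In this section we prove \cref{prop:step}. Let $(u,v),(u',v),(u',v')\in\mc Q$ and $\mc Q'=\mc Q\cup\{(u,v')\}$, with respect to a set of players $J$. We may assume that $(u,v')\notin\mc Q$, so the four tuples are distinct. Let $C$ be the constant of $\mc Q'$ in \cref{def:good}.

Fix $\kappa,\mu,\mc A,w$ as in that definition for $\mc Q$, together with an $n$-fold strategy. Write $\omega=\val^*(\mu,w)$ and $\alpha=\Pr[W\geq\omega+\kappa]$. For $z\in\mathbb C$, define
\[\mu_z=\mu+\frac{\kappa z}{4}\Big(\delta_{(u,v')}+\delta_{(u',v)}-\delta_{(u,v)}-\delta_{(u',v')}\Big).\]
For real $z\in(0,1]$, this is a probability distribution with support $\mc Q'$. It satisfies $\mu_z\geq\frac34\mu$ and $\mu_z(u,v')=\kappa z/4$.

\begin{lemma}\label{lem:contraction}
Let $|z|\leq1$ and $N\geq0$. Let $f$ and $g$ take values in the unit ball of a Hilbert space. Suppose that $f$ depends on $N$ questions for each player in $J$, and $g$ on $N$ questions for each player outside $J$. Then
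\[\Big|\sum_{s,t}\langle f(s),g(t)\rangle\prod_{i=1}^N\mu_z(s_i,t_i)\Big|\leq1.\]
\end{lemma}
\begin{proof}
First let $N=1$, and let $f,g$ be arbitrary complex-valued functions. Write $B_z(f,g)$ for the sum in the statement. Let $\|f\|$ and $\|g\|$ be the $L^2$ norms under the two marginals $\mu^J$ and $\mu^{J^c}$ of $\mu$. With $D=\E_{(s,t)\sim\mu}|f(s)-g(t)|^2$, we have
\[\operatorname{Re}B_0(f,g)=\tfrac12\big(\|f\|^2+\|g\|^2\big)-\tfrac12D\]
and
\[B_z(f,g)-B_0(f,g)=\frac{\kappa z}{4}\,\overline{\big(f(u)-f(u')\big)}\,\big(g(v')-g(v)\big).\]
The tuples $(u,v)$ and $(u',v)$ each have probability at least $\kappa$. Hence
\[|f(u)-f(u')|^2\leq2|f(u)-g(v)|^2+2|f(u')-g(v)|^2\leq2D/\kappa.\]
In the same way, the tuples $(u',v)$ and $(u',v')$ give $|g(v')-g(v)|^2\leq2D/\kappa$. So $|B_z(f,g)-B_0(f,g)|\leq D/2$, and therefore
\[\operatorname{Re}B_z(f,g)\leq\tfrac12\big(\|f\|^2+\|g\|^2\big).\]
Multiplying $f$ and $g$ by suitable complex numbers gives $|B_z(f,g)|\leq\|f\|\|g\|$.

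In other words, the matrix with entries $\mu_z(s,t)/\sqrt{\mu^J(s)\mu^{J^c}(t)}$ has operator norm at most one. Here $s$ and $t$ range over the supports of the two marginals, outside which $\mu_z$ vanishes. The $N$-th tensor power of this matrix, tensored with the identity of any Hilbert space, also has norm at most one. This implies the lemma.
\end{proof}

Choose the parameters
\[\theta=\kappa^2/20,\qquad\tau=\theta^2/11,\qquad\kappa'=\kappa\tau/12,\qquad m=\lfloor(\kappa')^Cn/2\rfloor.\]
Note that $m\leq\kappa n/4$. With $S$ a uniform $m$-subset of $[n]$, define the polynomial
\[\varphi(z)=\E_S\ \sum_{q\in\mc X^n}\ \sum_{a\in\mc A^n}p(a|q)\prod_{i\in S}\mu(q_i)\big(1+w(q_i,a_i)\big)\prod_{i\notin S}\mu_z(q_i).\]
We estimate it at zero, on the unit disc, and on the interval $[\tau,1]$.

\begin{claim}\label{claim:zero}
$\varphi(0)\geq\alpha(1+\omega+3\kappa/4)^m$.
\end{claim}
\begin{proof}
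We have $\varphi(0)=\E\E_S\prod_{i\in S}(1+w_i)$, where the game is played under $\mu^{\otimes n}$. Fix an outcome with $W\geq\omega+\kappa$, and draw $S$ one element at a time. After fewer than $m$ draws, the remaining payoffs have mean at least $W-m/n\geq\omega+3\kappa/4$. So for this outcome, $\E_S\prod_{i\in S}(1+w_i)\geq(1+\omega+3\kappa/4)^m$. All other outcomes contribute nonnegative amounts.
\end{proof}

\begin{claim}\label{claim:disc}
$|\varphi(z)|\leq(2|\mc A|)^m$ for all complex $z$ with $|z|\leq1$.
\end{claim}
\begin{proof}
Fix $S$, the questions $q_S$ and the answers $a_S$. Let $s$ and $t$ be the remaining questions of the players in $J$ and outside $J$, respectively. Summing $p(a|q)$ over the answers outside $S$ gives $\langle F(s)\psi,G(t)\psi\rangle$. Here $F(s)$ is the effect for the players in $J$ giving their part of $a_S$, and $G(t)$ is the corresponding effect for the other players.

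By \cref{lem:contraction}, the sum of this quantity against $\prod_{i\notin S}\mu_z(q_i)$ has modulus at most one. The weights $\prod_{i\in S}\mu(q_i)(1+w(q_i,a_i))$, summed over $q_S$ and $a_S$, total at most $(2|\mc A|)^m$.
\end{proof}

\begin{claim}\label{claim:interval}
$0\leq\varphi(z)\leq3(1+\omega+\kappa/4)^m$ for all real $z\in[\tau,1]$.
\end{claim}
\begin{proof}
On $\mc Q'$, define the payoff
\[w'(q,a)=\frac{\mu(q)\,(1+w(q,a))}{3\mu_z(q)}\in[0,1].\]
For any strategy, three times the expectation of $w'$ under $\mu_z$ equals the expectation of $1+w$ under $\mu$. So $\val^*(\mu_z,w')=(1+\omega)/3$.

Play our $n$-fold strategy under $\mu_z^{\otimes n}$, and let $W'$ be the average of the payoffs $w'_i$. By Maclaurin's inequality,
\[0\leq\varphi(z)=\E\E_S\prod_{i\in S}3w_i'\leq\E(3W')^m.\]
Every tuple of $\mc Q'$ has probability at least $\kappa'$ under $\mu_z$, and $\ln|\mc A|\leq1/\kappa'$. Since $\mc Q'$ is good,
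\[\Pr[3W'\geq1+\omega+3\kappa']\leq2\exp(-(\kappa')^Cn)\leq2\cdot3^{-m}.\]
As $3\kappa'\leq\kappa/4$ and $W'\leq1$, we conclude that $\varphi(z)\leq(1+\omega+\kappa/4)^m+2$.
\end{proof}

\begin{proof}[Proof of \cref{prop:step}]
Combining \cref{lem:circles} with the three claims gives
\[\alpha(1+\omega+3\kappa/4)^m\leq3(1+\omega+\kappa/4)^m(2|\mc A|)^{\theta m}.\]
Since $\ln(2|\mc A|)\leq2/\kappa$, we have $(2|\mc A|)^\theta\leq e^{\kappa/10}$. Since $\omega\leq1$ and $\kappa\leq1/2$, we also have
\[\frac{1+\omega+\kappa/4}{1+\omega+3\kappa/4}\leq1-\frac\kappa5\leq e^{-\kappa/5}.\]
Therefore $\alpha\leq3e^{-\kappa m/10}\leq4\exp(-\kappa(\kappa')^Cn/20)$. The number $\kappa'$ is an absolute constant times $\kappa^5$, so $\mc Q$ is good.
\end{proof}

\section{Make Alice and Charlie Guess Bob's Question}\label{sec:weight}

In this section we prove \cref{thm:weight}. We start with the operator inequality that allows resampling.

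\begin{lemma}\label{lem:resample}
Let $\rho$ be a state on $H_1\otimes H_2$. Let $(x,z)$ be a pair of finitely valued random variables with any joint distribution, and let $F(x)$ and $G(z)$ be effects on $H_1$ and $H_2$. Put $\overline F=\E F(x)$ and $\overline G=\E G(z)$. If $\alpha=\E\Tr\big[\rho\,(F(x)\otimes G(z))\big]$, then
\[\Tr\big[\rho\,(\overline F\otimes\overline G)\big]\geq\alpha^3/1152.\]
\end{lemma}
\begin{proof}
Let $\eta=\alpha/12$. Let $P$ and $R$ be the spectral projectors of $\overline F$ and $\overline G$ onto the eigenvalues that are at least $\eta$. For any effect $F$,
\[F\preceq F+(P-P^\perp)F(P-P^\perp)=2PFP+2P^\perp FP^\perp\preceq2P+2P^\perp FP^\perp.\]
The same holds for $G$ and $R$. Applying the two bounds in turn,
\[F(x)\otimes G(z)\preceq4P\otimes R+4I\otimes R^\perp G(z)R^\perp+2P^\perp F(x)P^\perp\otimes I.\]
Each of the last two terms depends on only one variable, and their expectations have norm at most $4\eta$ and $2\eta$. So $\alpha\leq4\Tr[\rho(P\otimes R)]+6\eta$, which means that $\Tr[\rho(P\otimes R)]\geq\alpha/8$. The lemma follows from $\overline F\otimes\overline G\succeq\eta^2P\otimes R$.
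\end{proof}

Let $\mc G$ be as in \cref{thm:weight}. By symmetry, we may assume that Charlie's answer set $\mc A^3$ has size $\ell$. Let $E_{AB}$ be the set of pairs of answers for Alice and Bob that some answer of Charlie extends to a win on $(0,0,1)$. Define $E_{BC}$ from $(1,0,0)$ and $E_{AC}$ from $(0,1,0)$ in the same way. Then
\begin{equation}\label{eq:triangle}
\text{no triple $(a,b,c)$ satisfies all of }(a,b)\in E_{AB},\quad(b,c)\in E_{BC},\quad(a,c)\in E_{AC}.
\end{equation}
Otherwise the players could answer $a,b,c$ on question $0$ and the extending answers on question $1$, contradicting $\val(\mc G)<1$.

In an $m$-fold play, we identify the questions of Alice, Bob and Charlie with the sets $x,y,z\subseteq[m]$ of coordinates where they receive $1$. Let $\mc D_{m,s}$ be the following distribution. The set $y$ is a uniform $s$-subset of $[m]$, and each other coordinate is placed in $x$ or in $z$, uniformly and independently.

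\begin{lemma}\label{lem:guess}
Let $1\leq s\leq m$. If an $m$-fold strategy wins all copies with probability $\beta$ under $\mc D_{m,s}$, then
\[\beta^3\leq1152\,(4\ell^3s/m)^s.\]
\end{lemma}
\begin{proof}
Let Bob measure first. Given his question $y$ and his answer $b$, Alice and Charlie hold a state $\rho_{y,b}$ that does not depend on $x$ or $z$. Choose $c^*\in(\mc A^3)^y$ uniformly at random. For fixed $(y,b,c^*)$, consider two events.
\begin{itemize}
\item Alice's event: $(a_i,b_i)\in E_{AB}$ for all $i\notin x\cup y$, and $(a_i,c_i^*)\in E_{AC}$ for all $i\in y$.
\item Charlie's event: $(b_i,c_i)\in E_{BC}$ for all $i\notin y\cup z$, and $c_i=c_i^*$ for all $i\in y$.
\end{itemize}
The first depends only on $(x,a)$ and the second only on $(z,c)$. So they are described by effects $F(x)$ and $G(z)$. If the players win all copies and $c^*$ agrees with $c$ on $y$, then both events hold. Under $\mc D_{m,s}$ they therefore hold together with probability at least $\beta\ell^{-s}$.

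Now run a second experiment with the same strategy. Draw $y$ and $c^*$ as before, but let $x$ and $z$ be \emph{independent} uniform subsets of $[m]\setminus y$. Given $y$, each of $x$ and $z$ has the same marginal as before. Apply \cref{lem:resample} for each $(y,b,c^*)$, and average using the convexity of $t\mapsto t^3$. In the second experiment, the two events hold together with probability at least $(\beta\ell^{-s})^3/1152$.

Define
\[\widehat y=\{i\notin x\cup z:(a_i,c_i)\in E_{AC}\}.\]
When both events hold, we have $\widehat y=y$. Indeed, every $i\in y$ lies outside $x\cup z$ and satisfies $(a_i,c_i)\in E_{AC}$. Every $i\notin x\cup y\cup z$ satisfies $(a_i,b_i)\in E_{AB}$ and $(b_i,c_i)\in E_{BC}$, so \eqref{eq:triangle} excludes it from $\widehat y$.

On the other hand, the distribution of $\widehat y$ given $(x,y,z)$ depends only on $(x,z)$, because Bob's choice of measurement does not affect the joint distribution of the other two answers. Every triple $(x,y,z)$ has probability at most $\binom ms^{-1}4^{-(m-s)}$, and there are $4^m$ pairs $(x,z)$. Hence
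\[\Pr[\widehat y=y]\leq\binom ms^{-1}4^{-(m-s)}\sum_{x,z}\sum_{y'}\Pr[\widehat y=y'\mid x,z]\leq4^s\binom ms^{-1}\leq(4s/m)^s.\]
Comparing the two bounds proves the lemma.
\end{proof}

\begin{proof}[Proof of \cref{thm:weight}]
Let $\eta=\mu_{\min}$, $m=\lfloor\eta n/2\rfloor$ and $s=\lfloor m/(8\ell^3)\rfloor$. By \cref{lem:guess}, every $m$-fold strategy wins under $\mc D_{m,s}$ with probability at most $11\cdot2^{-s/3}$. This bound is trivially true when $s=0$.

Consider an $n$-fold strategy played under $\mu^{\otimes n}$. Independently mark each coordinate $i$ with probability $\eta/\mu(q_i)$. Let $Y$ be the set of marked coordinates with question $(0,1,0)$, and let $D$ be the set of the other marked coordinates. Their sizes are binomial with means $\eta n$ and $2\eta n$. So both are at least $m$, except with probability $2e^{-\eta n/8}$. When they are, choose $s$ elements of $Y$ and $m-s$ elements of $D$ uniformly at random, and let $T$ be the set of chosen elements.

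Condition on $T$, and on the marks and questions outside $T$. The experiment is invariant under permutations of the coordinates, so $T\cap Y$ is a uniform $s$-subset of $T$. The questions in $T\cap D$ are independent and uniform on $\{(1,0,0),(0,0,1)\}$. Thus the questions in $T$ have distribution $\mc D_{m,s}$. Using $s\geq\eta n/(16\ell^3)-9/8$, we obtain
\[\val^*(\mc G^{\otimes n})\leq2e^{-\eta n/8}+11\cdot2^{-s/3}\leq17\cdot2^{-\eta n/(48\ell^3)}.\qedhere\]
\end{proof}

\end{document}
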